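\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\bC}{\mathbb C}\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathscr M}
\newcommand{\cN}{\mathscr N}\newcommand{\cK}{\mathcal K}
\newcommand{\fC}{\mathfrak C}\newcommand{\fY}{\mathfrak Y}
\newcommand{\fU}{\mathfrak U}\newcommand{\fL}{\mathfrak L}
\newcommand{\fD}{\mathfrak D}\newcommand{\fm}{\mathfrak m}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ob}{ob}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{theorem}[proposition]{Theorem}
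\newtheorem*{conj}{Conjecture}
\newtheorem*{stmt}{Statement}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}
\title{On the Tate conjecture for varieties of $K3^{[n]}$-type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Tate conjecture in higher codimension for smooth reductions of hyperk\"ahler varieties of $K3^{[n]}$-type, over finite fields of any characteristic. We prove it in codimension two on all powers, which settles it for fourfolds. We also prove it in every codimension on all powers, unless the Picard rank is at most three and the Frobenius eigenvalues satisfy an exceptional relation.
\end{abstract}
\maketitle

\section{Introduction}

This article concerns the following conjecture on a smooth projective variety $X$ over a finite field $k$ of characteristic $p$. Fix a prime $\ell\ne p$. A \emph{Tate class} is a cohomology class fixed by some power of Frobenius.

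\begin{conj}[$\mathrm T^c(X)$]
Every Tate class in $H^{2c}(X_{\bar k},\bQ_\ell(c))$ is a $\bQ_\ell$-linear combination of classes of algebraic cycles on $X_{\bar k}$.
\end{conj}

Let $n\geq 2$. We call $X$ a \emph{reduction of $K3^{[n]}$-type} if, after a finite extension of $k$, it is the special fibre of a smooth projective scheme over the integers of a $p$-adic field, whose generic fibre is deformation equivalent to the Hilbert scheme of $n$ points on a K3 surface. Nothing is assumed about $p$, the polarization, the Hodge numbers of $X$ or its deformations.

For K3 surfaces the proof of the conjecture was completed in \cite{Ch,MP,KM}. Zarhin treated powers of ordinary K3 surfaces \cite{Zar}, and Ito, Ito and Koshikawa treated the square of any K3 surface \cite{IIK}. Two recent preprints prove the algebraicity of the Kuga--Satake correspondence for K3 surfaces \cite{O1} and, through Milne's theorem \cite{Mil}, the Tate conjecture for abelian varieties over finite fields \cite{O2}.

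For reductions of hyperk\"ahler varieties, Charles proved the case of divisors under restrictions on $p$ \cite{Ch}. Hamacher, Yang and Zhao extended this, for large $p$, to families with $h^{2,0}=1$ and varying periods \cite{HYZ}. In higher codimension the closest result is due to Fu, Huang and Li \cite{FHL}. They prove the conjecture for all powers of a \emph{supersingular} symplectic variety of $K3^{[n]}$-type, provided that $p>2n$ and that it has a primitively polarized lift with the same Hodge numbers.

Let $\rho$ be the Picard rank of $X_{\bar k}$. Call $X$ \emph{neat} if the eigenvalues of Frobenius on $H^2(X_{\bar k},\bQ_\ell(1))$ satisfy only the multiplicative relations forced by duality (Definition \ref{def:neat}). Ordinary and supersingular reductions are neat. Our result is the following (see Theorems \ref{thm:main} and \ref{thm:five} and Proposition \ref{prop:one}).

\begin{thm}
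Let $X$ be a reduction of $K3^{[n]}$-type in any characteristic, and let $r\ge1$. Then $\mathrm T^c(X^r)$ holds
\begin{enumerate}
\item[(a)] for $c\le2$;
\item[(b)] for all $c$, if $X$ is neat or $\rho\ge5$;
\item[(c)] for $c\le10$, if $\rho=1$.
\end{enumerate}
\end{thm}

\begin{cor}
The Tate conjecture holds in all codimensions for every reduction of $K3^{[2]}$-type, and for every reduction of $K3^{[n]}$-type with $n\le 10$ and $\rho\ne3$.
\end{cor}

The rank $\rho$ turns out to be odd. Thus the only cases that we do not settle are those of non-neat $X$ with $\rho=3$ and $c\ge3$, or with $\rho=1$ and $c\ge11$. The preprints \cite{O1,O2} are needed only for non-neat $X$ with $\rho\ge5$.

The usual method lifts $X$ together with a given Tate class. This requires control of the deformations of $X$, which we do not have. We use instead that $p$-adically close varieties have the same reduction.

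Section \ref{sec:H2} reduces the conjecture to tensor powers of $H^2$, and Section \ref{sec:KS} recalls the Kuga--Satake construction. In Section \ref{sec:iso} we find many Hecke translates of a lift of $X$ which are so close to it that they also lift $X$. Markman's algebraic isometries between these lifts specialize to self-correspondences of $X$. Section \ref{sec:div} supplies the divisors, by moving line bundles along a $p$-adic curve as twisted sheaves. Part (a) and the neat case follow in Section \ref{sec:main}. In Section \ref{sec:five} we let Hecke translates converge to a variety of large Picard rank, possibly with bad reduction, and transfer cycles from there.

\section{Reduction to the second cohomology}\label{sec:H2}

From now on $X$ is a reduction of $K3^{[n]}$-type. It lifts to the ring of integers $O$ of a finite extension $K$ of $\bQ_p$, with uniformizer $\pi$ and residue field $k$. Let $h$ be an ample class on the lift. We fix an isomorphism $\bar K\cong\bC$, and we enlarge $K$ and $k$ whenever convenient.

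Put $H=H^2(X_{\bar k},\bQ_\ell(1))$, a space of dimension $23$, and let $F$ be Frobenius. It acts semisimply on $H$ (see Section \ref{sec:KS}). We may assume that its eigenvalues generate a torsion-free group. Two special cases of the conjecture will play a role.

\begin{stmt}[$\mathrm D(X)$]
All Tate classes in $H$ are algebraic.
\end{stmt}

\begin{stmt}[$\mathrm E(X)$]
All Tate classes in $H\otimes H$ are algebraic on $X\times X$.
\end{stmt}

This section is devoted to the following reduction.

\begin{proposition}\label{prop:red}
Suppose that for all $a\le c$ the Tate classes in $H^{\otimes a}$ are algebraic on $X^a$. Then $\mathrm T^c(X^r)$ holds for every $r$.
\end{proposition}

It rests on results of Markman and Charles--Markman.

\begin{lemma}\label{lem:kappa}
Let $Y$ be a complex projective variety of $K3^{[n]}$-type. There are algebraic classes $\kappa_i\in H^{2i}(Y\times Y,\bQ)$, $i\ge2$, such that the subspaces $\kappa_{i*}H^{4n-2}(Y)$ and $\kappa_{i*}H^{4n}(Y)$ generate the ring $H^*(Y,\bQ)$. The component of $\kappa_2$ in $H^2\otimes H^2$ is algebraic and nondegenerate.
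\end{lemma}

\begin{proof}
First let $Y=\Sigma^{[n]}$ for a K3 surface $\Sigma$. Write the Mukai vector of the universal ideal sheaf as $\sum u_i$, with $u_i\in H^*(\Sigma)\otimes H^{2i}(Y)$ and $u_0=v$. Multiply it by the exponential of a class in $H^2(Y,\bQ)$ so that $\langle u_1,v\rangle=0$ for the Mukai pairing. Then $u_1$ identifies $v^\perp$ with $H^2(Y)$, and the K\"unneth factors of the $u_i$ generate $H^*(Y,\bQ)$ \cite{M02}.

Let $\kappa=\mathrm{ch}\cdot\exp(-c_1/\mathrm{rk})$ be the normalized Chern character of the relative Ext complex on $Y\times Y$. By Grothendieck--Riemann--Roch, its component in $H^{2i}\otimes H^{2j}$ is $\pm\langle u_i,u_j\rangle$. Since $H^*(\Sigma,\bQ)=\bQ v\oplus v^\perp$, the components with $i=0,1$ recover all K\"unneth factors of $u_j$. This proves generation and nondegeneracy.

Both properties are preserved by parallel transport. For arbitrary $Y$, a parallel transport of $\kappa$ to $Y\times Y$ is algebraic by \cite{M20} and \cite[Sections 5--6]{CM}. Finally, the components of $\kappa_2$ in $H^4\otimes H^0$ and $H^0\otimes H^4$ are algebraic, being restrictions to fibres. Hence so is the remaining one.
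\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:red}]
Specialize the classes $\kappa_i$ to $X\times X$, and identify $H^2$ with $H^{4n-2}$ by multiplication with $h^{2n-2}$. By the lemma, $H^{2c}(X^r_{\bar k},\bQ_\ell(c))$ is a quotient of a finite direct sum of spaces $H^{\otimes a}$ with $0\le a\le c$, under a map given by algebraic correspondences. Frobenius is semisimple on this sum. Therefore every Tate class in the quotient is the image of a Tate class.
\end{proof}

\section{Passage to Kuga--Satake varieties}\label{sec:KS}

Let $V$ be the orthogonal complement of $h$ in the Betti cohomology $H^2(-,\bQ(1))$ of the lift. With the negative of the Beauville--Bogomolov form it has signature $(20,2)$. Put $G=\mathrm{GSpin}(V)$. Choose a maximal lattice $\Lambda\subset V$, and embed it primitively in a lattice $\Lambda^\diamond$ of signature $(m,2)$, $m\ge23$, which is self-dual at $p$.

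Let $M$ be the Shimura variety of $G$ with level $\cK_p\cK^p$, where $\cK_p$ is determined by $\Lambda$. For suitable small levels away from $p$, the Clifford algebra of $\Lambda^\diamond$ makes $M$ a closed subvariety of the generic fibre of a Siegel moduli scheme $\mathscr S$ over $\bZ_{(p)}$ \cite[Lemma 2.1.2]{Kis}. Let $\cM$ be the normalization of $\mathscr S$ in $M$, and let $A\to\cM$ be the universal abelian scheme. As $\cM$ is finite over $\mathscr S$, a point of $M(K)$ extends to $\cM(O)$ if $A$ has good reduction there.

We refer to \cite[Section 4]{AGHM} and \cite[Section 6]{HM} for the following notions. The representation $V$ defines subobjects $V_B,V_\ell,V_p,V_\dR,V_{\rm cris}$ of the endomorphisms of $H^1(A)$ in the various realizations, compatibly with the comparison isomorphisms. An endomorphism of $A$ is \emph{special} if its realizations lie in them. Over a connected base this can be tested at one point. At a complex point $s$, the special endomorphisms span the Hodge classes of $V_{B,s}$.

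\begin{theorem}\label{thm:Sh}
Let $x\in\cM(\bar k)$, and let $V(A_x)$ be the group of special endomorphisms of $A_x$.
\begin{enumerate}
\item[(a)] Let $I$ be the $\bQ$-group of self-quasi-isogenies of $A_x$ fixing the tensors which define $G$. Then $I_{\bQ_\ell}$ is the centralizer in $G_{\bQ_\ell}$ of a sufficiently divisible power of Frobenius. It is connected and reductive.
\item[(b)] $V(A_x)\otimes\bQ_\ell$ is the space of Tate classes in $V_{\ell,x}$.
\item[(c)] For $0\ne\xi\in V(A_x)$, the locus in $\Spec\widehat\cO_{\cM,x}$ to which $\xi$ deforms is a Cartier divisor, flat over $\bZ_p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is the theorem of Kisin, Madapusi Pera and Shin \cite{KMS}. Part (c) is proved in \cite[Section 7]{HM}, for all $p$, when $\dim M\ge4$.

Part (b) follows by the argument of \cite[Theorem 6.4]{MP}, which we recall. Apply (a) to $\Lambda^\diamond$. The space $T$ of Tate classes in $\Lambda^\diamond\otimes\bQ_\ell$ is nondegenerate and contains $\Lambda^\perp$, so $\dim T\ge3$. The span of the special endomorphisms for $\Lambda^\diamond$ contains $\Lambda^\perp$. By (a) and the Zariski density of rational points it is stable under $\mathrm{Spin}(T)$, so it equals $T$. Now take orthogonal complements of $\Lambda^\perp$.
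\end{proof}

We also need the following theorem of Markman.

\begin{theorem}[{\cite[Theorem 1.1]{M24}}]\label{thm:Markman}
Let $Y,Y'$ be complex projective varieties of $K3^{[n]}$-type. Every Hodge isometry $H^2(Y,\bQ)\to H^2(Y',\bQ)$ is induced by an algebraic correspondence.
\end{theorem}

It is convenient to replace the given lift by a general one.

\begin{lemma}\label{lem:family}
After enlarging $K$, there are an open subset $M^\circ\subset M_K$, a finite \'etale cover $S\to M^\circ$, a smooth family $Y\subset\bP^N_S$ of varieties of $K3^{[n]}$-type and a point $t\in S(K)$ such that:
\begin{enumerate}
\item[(a)] the pullbacks of $V_B,V_\ell,V_p,V_\dR$ to $S$ are compatibly identified with the primitive part of $H^2(Y/S)(1)$;
\item[(b)] the closure of $Y_t$ in $\bP^N_O$ is smooth with special fibre $X$;
\item[(c)] $V_{B,t}$ contains no nonzero Hodge class.
\end{enumerate}
\end{lemma}

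\begin{proof}
Embed the lift by a large multiple of $h$. By the local Torelli theorem, the period map on the generic fibre of the Hilbert scheme is smooth at the corresponding point. Take a transversal slice, and pass to a finite \'etale cover to lift the monodromy to the chosen level. By Borel's theorem we get an algebraic \'etale map $S\to M$ over $\bar K\cong\bC$, together with the identifications in (a).

These data descend to a finite extension of $K$. For $V_\ell$ and $V_p$ this holds because the geometric monodromy is absolutely irreducible, so that the isometry is unique up to sign. Compare \cite{And}.

Condition (b) holds on a $p$-adic neighbourhood of the original point. The map $S\to M_K$ is finite over some nonempty open subset $M^\circ$ of its image. By Baire's theorem the neighbourhood contains a point $t$ over $M^\circ$ which avoids the countably many Noether--Lefschetz divisors. Finally, shrink $S$.
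\end{proof}

Since $V_{\ell,t}$ is unramified, inertia acts on the Tate module of $A_t$ by scalars, hence through a finite group. After enlarging $K$, the point $t$ therefore has a reduction $x\in\cM(k)$, and all endomorphisms of $A_x$ are defined over $k$. We obtain
\[ H=V_{\ell,x}\oplus\bQ_\ell h. \]
In particular $F$ is semisimple on $H$.

We will twice use the following device. Let $s\in S(K)$. Suppose we are given finitely many morphisms from a neighbourhood of $s$ to $O$-schemes of finite type, under which $s$ extends to $O$-points. After rescaling local coordinates at $s$, we obtain $\Delta=\Spec O[[u_1,\dots,u_{20}]]$ and a map $\Delta[1/p]\to S$ such that all these morphisms extend to $\Delta$. The set $\Delta(O)$ is a $p$-adic neighbourhood of $s$. We call $\Delta$ a \emph{small polydisc} at $s$.

\section{Reduction from codimension two to divisors}\label{sec:iso}

Here we prove:

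\begin{proposition}\label{prop:DE}
$\mathrm D(X)$ implies $\mathrm E(X)$.
\end{proposition}

For K3 surfaces, Ito, Ito and Koshikawa combine the group $I$ with algebraic isometries on CM lifts \cite{IIK}. The next lemma takes the place of the CM lifts.

\begin{lemma}\label{lem:near}
Let $g\in I(\bQ)$ be sufficiently close to $1$ in $I(\bQ_p)$. Then the endomorphism $g^{-1}\oplus\mathrm{id}$ of $H$ is induced by an algebraic self-correspondence of $X_{\bar k}$.
\end{lemma}

\begin{proof}
The scheme $\mathscr S$ classifies polarized abelian schemes with level structure, up to isogenies prime to $p$. Write $t=(A_t,\lambda,\eta)$, where the level structure $\eta$ respects the tensors. The element $g$ acts on the rational prime-to-$p$ Tate module of $A_t$ and commutes with the Galois action. Hence
\[ t_g=(A_t,\lambda,g\circ\eta) \]
is a point of $\mathscr S(O)$. Its generic point lies on $M$, since it is the Hecke translate of $t$ by $\eta^{-1}g\eta\in G(\mathbb A_f^p)$. The identity of $A_t$ gives a Hodge isometry $\iota\colon V_{B,t}\to V_{B,t_g}$.

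Fix $j$. For $\nu\gg0$, every element of $p^\nu\End(A_x)$ lifts to $A_t\otimes O/\pi^j$. So if $g$ is close enough to $1$, it lifts to a prime-to-$p$ self-quasi-isogeny of $A_t\otimes O/\pi^j$. This lift is an isomorphism from $t$ to $t_g$ modulo $\pi^j$. Thus $t_g\to t$ in $M(K)$ as $g\to1$.

Let $\Delta$ be a small polydisc at $t\in S(K)$ for the maps to $\cM$ and to the Hilbert scheme of $\bP^N_O$. Since $S\to M_K$ is \'etale, we may regard $t_g$ as a point of $\Delta(O)$. Both $Y_t$ and $Y_{t_g}$ then have smooth reduction $X$. As $\Delta$ is normal, the isomorphism of lisse sheaves in Lemma \ref{lem:family}(a) extends from $\Delta[1/p]$ to $\Delta$. So the specialization maps for $Y$ agree with those for $A$.

The identification of the reduction of $t_g$ with $x$ is the one which respects level structures, namely $g^{-1}$. Hence $\iota$ specializes to $g^{-1}$ on $V_{\ell,x}$. By Theorem \ref{thm:Markman}, $\iota\oplus\mathrm{id}$ is induced by a cycle on $Y_t\times Y_{t_g}$ over $\bar K$. Its specialization is the required correspondence.
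\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:DE}]
Lemma \ref{lem:kappa} provides a nondegenerate algebraic class in $H\otimes H$. Applying correspondences to its first factor, we see that it suffices to show that $\End_F(H)$ is spanned by algebraic correspondences.

Write $H=H^F\oplus T$, with $T$ stable under $F$. The summand $\End(H^F)$ is spanned by the maps $z\mapsto (z\cdot D\cdot h^{2n-2})D'$ for divisors $D,D'$, by $\mathrm D(X)$ and hard Lefschetz. It remains to treat $\End_F(T)$.

The group $I$ is unirational, so the elements in Lemma \ref{lem:near} are Zariski dense in it. Over $\bar\bQ_\ell$, write $T=\bigoplus_i(T_{\alpha_i}\oplus T_{\alpha_i^{-1}})$ as a sum of eigenspaces. By Theorem \ref{thm:Sh}(a), $I$ acts on $T$ through the full group $\prod_i\mathrm{GL}(T_{\alpha_i})$. The eigenspaces are pairwise non-isomorphic irreducible representations of this group. Its linear span is therefore all of $\End_F(T)\otimes\bar\bQ_\ell$.
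\end{proof}

\section{Divisors}\label{sec:div}

The results on divisors quoted in the introduction restrict the characteristic, so we need a separate proof of the following.

\begin{proposition}\label{prop:D}
$\mathrm D(X)$ holds.
\end{proposition}

As in \cite{Ch,MP}, a special endomorphism gives a line bundle on some fibre $Y_s$. That fibre need not be a lift of $X$. Our task is to move the line bundle from $s$ to $t$, across fibres whose reduction is unknown. For smooth families in characteristic $p$, the analogous statement is the variational Tate conjecture for divisors \cite{Mor}.

All \v Cech cochains below are alternating. Let $c$ be a $2$-cocycle of units on a cover $(U_i)$. A \emph{$c$-twisted sheaf} consists of coherent sheaves on the $U_i$ and isomorphisms $g_{ij}$ on the overlaps with $g_{ij}g_{jk}g_{ki}=c_{ijk}$.

\begin{definition}
Let $Z$ be a smooth projective variety over a $p$-adic field. A class $\varphi\in H^2(Z,\cO_Z)$ is \emph{split} if the following holds after a finite field extension. On some finite affinoid cover, a positive multiple of $\varphi$ is represented by a cocycle $a$ with $|a|\le|p|^2$ for which an $\exp(a)$-twisted line bundle exists.
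\end{definition}

Given a line bundle on $X_{\bar k}$, lift its transition functions to units $\tilde g$ on the formal completion of the smooth model of $Y_t$. The class of $\log\delta\tilde g$ defines the obstruction map of Berthelot and Ogus \cite[Section 3]{BO},
\[ \ob\colon\Pic(X_{\bar k})\otimes\bQ\longrightarrow H^2(Y_t,\cO)\otimes\bar K. \]
It is $\bQ$-linear and kills $h$. Its source has dimension $\rho$, because $k$ is finite.

\begin{lemma}\label{lem:ob}
Every split class in $H^2(Y_t,\cO)$ lies in the image of $\ob$.
\end{lemma}

\begin{proof}
Let $(\Spf R_\alpha)$ be a finite affine cover of the formal smooth model. Represent the class of $a$ by a cocycle $a'$ on its generic fibre. On a common refinement we have $a'-a=\delta e$. After multiplying by a power of $p$, we may assume $|a'|,|e|\le|p|^2$. Multiplying the gluing maps by $\exp(e)$ and descending from the refinement gives an $\exp(a')$-twisted line bundle.

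Its pieces are invertible $R_\alpha[1/p]$-modules. They extend to the regular rings $R_\alpha$, so we may assume them trivial after refining the formal cover. Thus $\exp(a')=\delta g$ for units $g_{\alpha\beta}\in R_{\alpha\beta}[1/p]$. Since $X$ is integral, $g_{\alpha\beta}=\pi^{\nu_{\alpha\beta}}\tilde g_{\alpha\beta}$ with $\tilde g_{\alpha\beta}\in R_{\alpha\beta}^\times$ and $\delta\nu=0$. Hence $\delta\tilde g=\exp(a')$. The reduction of $\tilde g$ is a line bundle with obstruction $[a']$.
\end{proof}

\begin{lemma}\label{lem:model}
Let $W$ be smooth and projective over a noetherian $K$-algebra $R$, let $s$ be a $K$-point of $\Spec R$, and let $E_1,\dots,E_r$ be vector bundles on $W_s$. There is an embedding $W\subset\bP^N_R$ such that the $E_i$ extend to vector bundles on the closure of $W_s$ in $\bP^N_O$.
\end{lemma}

\begin{proof}
Start with any embedding, and extend the $E_i$ coherently to the closure of $W_s$. By Raynaud--Gruson flattening, they extend to vector bundles on a blow-up $\mathscr W$ with centre in the special fibre. For suitable $e\gg0$ there is a very ample bundle on $\mathscr W$ extending $\cO(e)$, and the restriction $H^0(W,\cO(e))\to H^0(W_s,\cO(e))$ is surjective. Lift an $O$-basis of the sections on $\mathscr W$, and add generators of the kernel of the restriction. These sections embed $W$, and the closure of $W_s$ is now $\mathscr W$.
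\end{proof}

\begin{proposition}\label{prop:cont}
Let $C$ be a connected smooth affinoid curve over $K$, and let $Z\to C$ be smooth and projective with geometrically connected fibres. Let $\xi$ be a horizontal section of $H^2_\dR(Z/C)$, with image $\varphi\in H^2(Z,\cO_Z)$. If $\xi(s)=c_1(L)$ for one $s\in C(\bar K)$ and a line bundle $L$ on $Z_s$, then $\varphi(z)$ is split for every $z\in C(\bar K)$.
\end{proposition}

\begin{proof}
We may enlarge $K$ and work on the component of $s$, since it surjects onto the original curve. So let $s$ and $L$ be defined over $K$.

Embed $Z$ by Lemma \ref{lem:model} so that $L$ extends to a line bundle $\fL$ on the closure of $Z_s$. The map from $C$ to the Hilbert scheme extends to an admissible formal model $\fC$ of $C$ \cite{BL}. This gives a flat family $\fY\subset\bP^N\times\fC$. Choose a finite affine cover $(\fU_i)$ of $\fY$ whose restriction to $\fY_s$ trivializes $\fL$. Represent $\varphi$ by a cocycle $a$ on its generic fibre.

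\medskip\noindent\emph{Step 1: twisted sheaves near $s$.}
Choose a closed disc $D\subset C$ with coordinate $u$ and centre $s$. If $D$ is small, the inclusion extends to a map $\fD=\Spf O\langle u\rangle\to\fC$ which is constant modulo $p^2u$. Then $\fY_\fD$ agrees with $\fY_s\times\fD$ modulo $p^2u$. Lift the transition functions of $\fL$ accordingly to units $\tilde g_{ij}$ on $\fY_\fD$. We have $\delta\tilde g=\exp(b)$ with $b$ divisible by $p^2u$.

Up to signs, $(b,d\log\tilde g,0)$ is a \v Cech cocycle in the de Rham complex of $Z_D$ over $K$. Its image in $H^2_\dR(Z_D/D)$ is therefore horizontal. At $s$ it equals $c_1(L)$, so it is $\xi|_D$. Hence $[b]=\pm\varphi|_D$. Inverting $\fL$ and $\tilde g$ if necessary, we can write $a=b+\delta e$ over $D$.

Choose $N_0>0$ such that $N_0a$ and $N_0e$ are integral and divisible by $p^2$. Put $c=\exp(N_0a)$, a cocycle on all of $\fY$. Then $\tilde g^{N_0}\exp(N_0e)$ defines a $c$-twisted line bundle $\fL'$ on $\fY_\fD$, with the same reduction as $\fL^{N_0}$. Note that $c\equiv1\bmod\pi$, so twisted sheaves in characteristic $p$ are ordinary sheaves.

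By Langton's theorem (\cite{Lgt}, \cite[Appendix 2.B]{HL}, \cite{Lan}), the generic fibre of $\fL^{N_0}$ has a flat extension to $\fY_s$ with Gieseker semistable reduction. After scaling, it has the form $J\otimes\fL^{N_0}$ for an ideal $J$ containing some $\pi^\nu$. Let $P$ be its Hilbert polynomial.

If $z\in D(K)$ and $u(z)\in\pi^{\nu+1}O$, then $\fY_z$ and $\fY_s$ agree modulo $\pi^{\nu+1}$. So $J$ determines an ideal $J_z\ni\pi^\nu$ on $\fY_z$, and $J_z/\pi J_z=J/\pi J$. Thus, for infinitely many $z$, the $c$-twisted sheaf $J_z\otimes\fL'_z$ is $O$-flat with semistable reduction of Hilbert polynomial $P$.

\medskip\noindent\emph{Step 2: a parameter space.}
Put $\fC_j=\fC\otimes O/\pi^j$. Let $\cN_j$ be the stack over $\fC_j$ of flat families of $c$-twisted sheaves whose fibres are semistable with Hilbert polynomial $P$. Modulo $\pi^j$ the cocycle $c$ has values in $\mu_{p^j}$, so these are sheaves of weight one on a $\mu_{p^j}$-gerbe. Hence $\cN_j$ is algebraic and locally of finite type \cite[Section 8]{Hall}. Moreover $\cN_j=\cN_{j+1}\times_{\fC_{j+1}}\fC_j$.

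The stack $\cN_1$ is the usual stack of semistable sheaves. It is of finite type by Langer's boundedness theorem \cite{Lan}, and universally closed over $\fC_1$ by Langton's theorem.

Choose a smooth surjection $\Spec B_1\to\cN_1$. Smooth affine charts lift along thickenings of stacks \cite{St}, so it lifts to compatible smooth surjections $\Spec B_j\to\cN_j$. The ring $B=\varprojlim B_j$ is topologically of finite type over $O$. Let $Q$ be the adic generic fibre of $\Spf B$, and let $\Omega$ be its image in the adic space $C$.

Let $E$ be a complete algebraically closed extension of $K$, with integers $O_E$ and residue field $\tilde E$. Smoothness and Hensel's lemma give the following property.
\begin{quote}
$(*)$ Given compatible points of $\cN_j(O_E/\pi^j)$, every lift of the induced $\tilde E$-point to $\Spec B_1$ extends to a lift $B\to O_E$.
\end{quote}
In particular $\Omega$ contains the infinitely many points found in Step 1.

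\medskip\noindent\emph{Step 3: $\Omega$ is stable under specialization.}
Let $z'$ be a specialization of the image of $q\in Q$. The rank one generization of $q$ is given by a map $B\to O_E$, with $E$ as above. The point $z'$ is given by the induced $E$-point of $C$ together with a valuation ring $E^+\subset O_E$. The image $\tilde E^+$ of $E^+$ in $\tilde E$ is a valuation ring, and we get a map $\Spec\tilde E^+\to\fC_1$.

After enlarging $E$, universal closedness extends our $\tilde E$-point of $\cN_1$ to $\tilde E^+$. This ring is strictly henselian, so the extension lifts to a map $B_1\to\tilde E^+$. By $(*)$ we obtain a new map $B\to O_E$, over the same $E$-point of $C$, whose reduction has values in $\tilde E^+$. It therefore has values in $E^+$, and defines a point of $Q$ above $z'$.

\medskip\noindent\emph{Step 4: conclusion.}
Let $Q'\subset Q$ be defined by the ideal of $\cO(C)$-torsion in $B[1/p]$. It is flat over $C$, because $\cO(C)$ is a Dedekind domain. Its image $\Omega'$ is thus open and quasi-compact (\cite{BL}, \cite[Section 1.7]{Hub}). The torsion ideal is killed by one nonzero function, so $\Omega\setminus\Omega'$ is a finite set of classical points.

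The closure of $\Omega'$ consists of the specializations of its points, and a proper specialization is never a classical point. By Step 3, $\Omega'$ is closed. By Step 2 it is nonempty. Hence $\Omega'=C$.

Every $z\in C(\bar K)$ therefore lifts to $Q(\bar K)$. After enlarging $K$, we get an $O$-flat $c$-twisted sheaf on $\fY_z$ whose reduction has dimension $\dim Z_z$. Its support is flat over $O$, so its generic fibre $\mathcal F$ has rank $r>0$. As $Z_z$ is smooth, $(\bigwedge^r\mathcal F)^{\vee\vee}$ is a line bundle twisted by $\exp(rN_0a)$.
\end{proof}

It remains to find suitable curves.

\begin{lemma}\label{lem:curve}
Let $0\ne\xi\in V(A_x)$. There are a complete normal local domain $R'$ of dimension two, flat over $O$ with finite residue field, and a map $\Spec R'\to\cM$ centred at $x$, such that $\Spec R'[1/p]$ contains a point above $t$ and infinitely many points to which a positive multiple of $\xi$ lifts.
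\end{lemma}

\begin{proof}
Let $R$ be the completed local ring of $\cM\otimes O$ at $x$. Let $\mathfrak t\subset R$ be the prime defined by $t$; it has height $20$. Let $f_a\in R$ define the locus to which $p^a\xi$ deforms. By Theorem \ref{thm:Sh}(c), $\dim R/(\pi,f_a)\le19$.

A non-maximal prime containing $\pi$ does not contain $\mathfrak t$. By countable prime avoidance in complete local rings \cite{SV}, we can choose successively $g_1,\dots,g_{19}\in\mathfrak t$ such that $R/(\pi,f_a,g_1,\dots,g_{19})$ is Artinian for all $a$. Let $\mathfrak p\subset\mathfrak t$ be minimal over $(g_1,\dots,g_{19})$. Then $\mathfrak p\ne\mathfrak t$, so $\dim R/\mathfrak p=2$. Let $(R',\fm)$ be the normalization of $R/\mathfrak p$.

The ring $R'$ is Cohen--Macaulay with parameters $\pi,f_a$. Hence $R'/f_a$ is finite and flat over $O$. The obstruction to lifting $p^a\xi$ from $R'/f_a$ to $R'/\fm f_a$ is additive and killed by $p$. Thus $f_{a+1}\in\fm f_a$, and the lengths of the finite schemes $Z_a=\Spec(R'/f_a)[1/p]$ are strictly increasing.

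On the other hand, $Z_a$ is open in $Z_{a+1}$. Indeed, $A[p]$ is \'etale in characteristic zero. So if the lift of $p^{a+1}\xi$ kills $A[p]$ at a point of $Z_{a+1}$, it does so on the connected component of that point, and then on its flat closure. There it is divisible by $p$. Consequently the number of points of $Z_a$ is unbounded.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:D}]
For $\xi\in V(A_x)$, let $\xi_t\in V_{\dR,t}$ correspond to its crystalline realization. Let $\varphi_\xi$ be the image of $\xi_t$ in
\[ V_{\dR,t}/\mathrm{Fil}^0=H^2(Y_t,\cO). \]
If $\varphi_\xi=0$, then $\xi_t$ preserves the Hodge filtration of $A_t$, so a multiple of $\xi$ lifts to $A_t$ \cite[Theorem 3.15]{BO}. By Lemma \ref{lem:family}(c), the additive map $\xi\mapsto\varphi_\xi$ is therefore injective.

We claim that $\varphi_\xi$ is split for $\xi\neq0$. Let $\mathcal C$ be the rigid generic fibre of $\Spf R'$, with $R'$ as in Lemma \ref{lem:curve}. It is a connected smooth curve and an increasing union of affinoids, and its points are the closed points of $\Spec R'[1/p]$ \cite[7.1.9, 7.3.5]{dJ}. On a model of each of these affinoids, the ideal $\fm$ is nilpotent modulo $p$. Hence $\xi$ extends to a rational endomorphism of $A$ modulo $p$. By the crystalline description of de Rham cohomology \cite[Section 2]{BO}, it gives a horizontal endomorphism of $H^1_\dR(A/\mathcal C)$. This has value $\xi_t$ at $t$, so it is a section of $V_\dR$.

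Only finitely many points of $\mathcal C$ do not map to $M^\circ$. Remove the zeros of an element of $R'$ which vanishes at them but not at the chosen point above $t$. Pull back the finite \'etale cover $S\to M^\circ$, and take the component through $t$. It surjects onto the punctured curve, so it contains a point $s$ to which a multiple of $\xi$ lifts. By the Lefschetz $(1,1)$ theorem, a multiple of our section has value $c_1(L)$ at $s$, for a line bundle $L$ on $Y_s$. The component is again an increasing union of affinoids, so $s$ and $t$ lie in a connected affinoid. Proposition \ref{prop:cont} proves the claim.

By Lemma \ref{lem:ob}, the image of $\ob$ has dimension at least $\operatorname{rk}V(A_x)$. Since $\ob(h)=0$, we get $\rho\ge1+\operatorname{rk}V(A_x)$. By Theorem \ref{thm:Sh}(b), the right-hand side is the dimension of the space of Tate classes in $H$.
\end{proof}

\section{Main result}\label{sec:main}

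We now combine the previous sections. Recall that the eigenvalues of $F$ on $H$ generate a torsion-free group. By duality, those different from $1$ can be listed without repetition as $\alpha_1^{\pm1},\dots,\alpha_g^{\pm1}$, and $\alpha_i$ has the same multiplicity as $\alpha_i^{-1}$. In particular $\rho=\dim H^F$ is odd.

\begin{definition}\label{def:neat}
The reduction $X$ is \emph{neat} if $\alpha_1,\dots,\alpha_g$ are multiplicatively independent.
\end{definition}

Supersingular reductions have $g=0$ and are neat. Ordinary ones, for which $H^2_{\rm cris}(1)$ has slopes $-1,0,\dots,0,1$, are neat by Zarhin's argument \cite{Zar}. Indeed, by Kronecker's theorem each $\alpha_i$ is a non-unit at some place above $p$, and at that place all other $\alpha_j$ are units. Here and below we use the theorem of Katz and Messing that the $\ell$-adic and crystalline characteristic polynomials agree.

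\begin{theorem}\label{thm:main}
Let $X$ be a reduction of $K3^{[n]}$-type and let $r\geq 1$. Then $\mathrm T^c(X^r)$ holds for $c\le2$. If $X$ is neat, it holds for all $c$.
\end{theorem}

\begin{proof}
Propositions \ref{prop:D} and \ref{prop:DE} give $\mathrm D(X)$ and $\mathrm E(X)$. The first assertion follows from Proposition \ref{prop:red}.

Over $\bar\bQ_\ell$, the Tate classes in $H^{\otimes a}$ are spanned by tensor products of eigenvectors whose eigenvalues have product $1$. If $X$ is neat, then $\alpha_i$ and $\alpha_i^{-1}$ occur equally often in such a tensor. Up to a permutation of the factors, it is thus a product of Tate classes in $H$ and in $H\otimes H$. So it is algebraic, and Proposition \ref{prop:red} applies again.
\end{proof}

\begin{corollary}
Every reduction of $K3^{[2]}$-type satisfies the Tate conjecture in all codimensions. This includes the variety of lines on any smooth cubic fourfold over any finite field.
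\end{corollary}

\begin{proof}
Codimension three follows from codimension one by hard Lefschetz. A smooth cubic lifts to characteristic zero, and the relative scheme of lines of the lift is smooth and projective.
\end{proof}

\section{Reduction to abelian varieties in large Picard rank}\label{sec:five}

When $X$ is not neat, its powers carry Tate classes which do not come from $H$ and $H\otimes H$. We can still treat them if the Picard rank is large.

\begin{theorem}\label{thm:five}
If $\rho\ge5$, then $\mathrm T^c(X^r)$ holds for all $c$ and $r$.
\end{theorem}

The proof uses two further results. For a complex projective K3 surface, the Kuga--Satake embedding of its transcendental cohomology is induced by an algebraic cycle \cite{O1}. Abelian varieties over finite fields satisfy the Tate conjecture in all codimensions \cite{O2,Mil}.

If $\rho=23$, then $X$ is neat. So assume $\rho<23$ throughout this section.

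\begin{lemma}\label{lem:slopes}
The negative slopes of $D=D_{\rm cris}(V_{p,t})$ have sum $-1$. The negative slope part comes from a nonzero isotropic subrepresentation $V_-\subset V_{p,t}$, and all Hodge--Tate weights of $V_-^\perp/V_-$ are zero.
\end{lemma}

\begin{proof}
By $\mathrm D(X)$, some eigenvalue is not a root of unity. So the negative slope part $D_-$ is nonzero, and its Newton number is an integer $t_N(D_-)\le-1$. The Hodge filtration of $D$ has graded pieces of dimensions $1,20,1$ in degrees $-1,0,1$. Thus $t_H(D_-)\ge-1$. Weak admissibility gives $t_H(D_-)\le t_N(D_-)$, so both equal $-1$, and $D_-$ comes from a subrepresentation $V_-$. It is isotropic for slope reasons. The degree $-1$ occurs in $D_-$, and by duality the degree $1$ occurs in $D/D_-^\perp$.
\end{proof}

The next step is a compactness argument in the manner of Tate \cite{Tate}.

\begin{lemma}\label{lem:limit}
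After enlarging $K$, there is a convergent sequence $s_j\to s$ in $S(K)$ with the following properties. Each $H^2(Y_{s_j},\bQ)$ is Hodge isometric to $H^2(Y_t,\bQ)$, the geometric Picard rank of $Y_s$ is at least $\rho$, and $A_s$ has good reduction.
\end{lemma}

\begin{proof}
Lift $t$ to the tower of all levels at $p$ above $M$. The Galois action on this lift is given by a homomorphism $\tau\colon\mathrm{Gal}(\bar K/K)\to\cK_p$. It has values in the parabolic subgroup $P\subset G_{\bQ_p}$ stabilizing $V_-$. Choose $\gamma\in P(\bQ_p)$, central in a Levi subgroup, such that conjugation by $\gamma$ contracts the unipotent radical. After enlarging $K$, all the homomorphisms $\tau_j=\gamma^j\tau\gamma^{-j}$, $j\ge0$, have values in $\cK_p$. They converge uniformly to the projection $\tau_\infty$ of $\tau$ to the Levi subgroup.

The Hecke translate $t_j$ of the lift by $\gamma^{-j}$ is then a $K$-rational point of $M$, with Galois representation $\tau_j$. The abelian variety $A_{t_j}$ is isogenous to $A_t$, so $t_j$ lies in the compact set $\cM(O)$. Pass to a subsequence converging to a point $t_\infty$.

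By Krasner's lemma, the fibres of a finite \'etale cover over nearby $K$-points are isomorphic. Since $\cK_p$ is compact, it follows that the representation at $t_\infty$ is conjugate to $\tau_\infty$. Thus
\[ V_{p,t_\infty}\cong V_-\oplus(V_-^\perp/V_-)\oplus V_-^\vee. \]
By Lemma \ref{lem:slopes}, the slope zero part of the isocrystal at $t_\infty$ lies in $\mathrm{Fil}^0$.

Let $x'$ be the reduction of $t_\infty$. A special endomorphism of $A_{x'}$ has slope zero, so a multiple of it lifts to $A_{t_\infty}$ \cite[Theorem 3.15]{BO}. The point $x'$ is also the reduction of $t_j$ for large $j$, so $V_{\ell,x'}\cong V_{\ell,x}$ as Frobenius modules. By Theorem \ref{thm:Sh}(b), $V_{B,t_\infty}$ contains $\rho-1$ independent Hodge classes.

Hecke orbits are dense in $M(\bC)$, so some Hecke correspondence carries $t_\infty$ to a point of $M^\circ$. Lift that point to $s\in S(K)$, enlarging $K$. The correspondence and the map $S\to M^\circ$ are \'etale, so the $t_j$ give points $s_j\to s$. Hecke correspondences preserve the isogeny class of $A$ and the Hodge isometry class of $V_B$. The isometries extend to $H^2$ by $h\mapsto h$.
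\end{proof}

We do not know that $Y_s$ has good reduction, and the next lemma does not require it. Say that an abelian variety $B$ \emph{covers} $H^2(Z)$ if $H^2(Z)$ lies in the span of the images of $H^*(B)$ under algebraic correspondences from $B$ to $Z$.

\begin{lemma}\label{lem:transfer}
Let $B$ be an abelian variety over $K$ with good reduction. If $B$ covers $H^2(Y_s)$, then its reduction covers $H^2(X_{\bar k})$.
\end{lemma}

\begin{proof}
Finitely many correspondences $\beta_i$ on $B\times Y_s$ suffice. After enlarging $K$, they are polynomials in the Chern classes of finitely many vector bundles. Apply Lemma \ref{lem:model} to $B\times Y$ over an affine neighbourhood of $s$. Let $\Delta$ be a small polydisc at $s$ for the resulting map to the Hilbert scheme. We obtain a flat projective model $\mathscr W\to\Delta$ of $B\times Y$, and the bundles extend to $\mathscr W_s$. Let $\bar\beta_i\in H^*(\mathscr W_{\bar k})$ be the same polynomials in the Chern classes of their restrictions to the closed fibre.

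By proper base change, $\bar\beta_i$ extends to a class on $\mathscr W$ over the strict henselization $\Delta^{sh}$. Over the connected scheme $\Delta^{sh}[1/p]$, it defines a section of the lisse sheaf with fibres $H^*(B)\otimes H^*(Y_z)$. The value of this section at $s$ is $\beta_i$. Choose $j$ with $s_j\in\Delta(O)$, and let $\beta_i'$ be the value at $s_j$. The images of the $\beta_i'$ again span a space containing $H^2(Y_{s_j})$.

By Theorem \ref{thm:Markman} there is a correspondence $\Gamma$ from $Y_{s_j}$ to $Y_t$ which is bijective on $H^2$. It suffices to show that the classes $(\mathrm{id}_B\times\Gamma)_*\beta_i'$ specialize to algebraic classes.

Let $\mathscr Z$ be the smooth model of $B\times Y_t$. After enlarging $K$, let $\Theta$ be a geometrically irreducible component of the cycle $\mathrm{id}_B\times\Gamma$. Let $\bar\Theta\subset\mathscr W_{s_j}\times_O\mathscr Z$ be its closure, with projections $p_1,p_2$. It is flat and proper over $O$, so its trace map commutes with specialization. For every $y\in H^*(\mathscr Z_{\bar k})=H^*(\mathscr Z_{\bar K})$ this gives
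\[ \int_\Theta p_1^*\beta_i'\cup p_2^*y=\int_{[\bar\Theta_{\bar k}]}p_1^*\bar\beta_i\cup p_2^*y. \]
By Poincar\'e duality, $\Theta_*\beta_i'$ specializes to the class of $p_{2*}(p_1^*\bar\beta_i\cap[\bar\Theta_{\bar k}])$. This class is algebraic, because Chern classes of vector bundles act on the Chow groups of any scheme of finite type over a field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:five}]
Take $s$ as in Lemma \ref{lem:limit}. The transcendental part $T$ of $H^2(Y_s,\bQ)$ has dimension at most $18$. By Hasse--Minkowski it embeds isometrically in the rational K3 lattice. By surjectivity of the period map, it is Hodge isometric to the transcendental part of a projective K3 surface $\Sigma$. Witt's theorem extends this to a Hodge isometry $H^2(\Sigma^{[n]},\bQ)\cong H^2(Y_s,\bQ)$, which is algebraic by Theorem \ref{thm:Markman}.

Let $B$ be the square of the Kuga--Satake variety of $T$. The transpose of the cycle of \cite{O1}, together with divisor classes, shows that $B$ covers $H^2(\Sigma)$. Hence it covers $H^2(\Sigma^{[n]})$ and $H^2(Y_s)$. The Hodge structure $H^1(A_s)$ is a sum of copies of the even Clifford algebra of $T$. So $B$ is an isogeny factor of a power of $A_s$, and it has good reduction after enlarging $K$.

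By Lemma \ref{lem:transfer}, the reduction $B_k$ covers $H^2(X_{\bar k})$. Frobenius is semisimple on the cohomology of $B_k^a$. Therefore every Tate class in $H^{\otimes a}$ is a sum of images of Tate classes on $B_k^a$ under algebraic correspondences. These are algebraic by \cite{O2,Mil}, and we conclude by Proposition \ref{prop:red}.
\end{proof}

At the other extreme, in Picard rank one, exceptional Tate classes can only appear in high degree.

\begin{proposition}\label{prop:one}
If $\rho=1$, then $\mathrm T^c(X^r)$ holds for $c\le10$ and all $r$.
\end{proposition}

\begin{proof}
Each irreducible factor over $\bQ$ of the characteristic polynomial of $F$ on $V_{\ell,x}$ has a root of negative $p$-adic valuation, by Kronecker's theorem. It cuts out a subisocrystal whose negative slopes have sum at most $-1$. By Lemma \ref{lem:slopes}, the polynomial is a power of one irreducible factor. Its degree $2g$ divides $22$. If $g=1$, then $X$ is neat.

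If $g=11$, the Galois group contains an element of order $11$. We may number the roots so that it permutes $\alpha_1,\dots,\alpha_{11}$ cyclically. The relations among the $\alpha_i$ then span a submodule of $\bQ[\bZ/11]=\bQ\oplus\bQ(\zeta_{11})$. This submodule does not contain the second summand, because $\alpha_1/\alpha_2$ is not a root of unity. So every relation is a power of $\alpha_1\cdots\alpha_{11}=1$. Hence for $a\le10$ the argument of Theorem \ref{thm:main} applies to $H^{\otimes a}$.
\end{proof}

By hard Lefschetz, the Tate conjecture for $X$ itself only has to be checked in codimensions $c\le n$. Theorem \ref{thm:five} and Proposition \ref{prop:one} therefore give it for $n\le10$ and $\rho\ne3$, which completes the proof of the Corollary in the introduction.

\end{document}
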